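\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prb}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{re}[thm]{Remark}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Trop}{\operatorname{Trop}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\bU}{\overline{U}}
\newcommand{\bC}{\overline{C}}
\newcommand{\bY}{\overline{Y}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Faithful tropicalisation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
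Given any subvariety of a torus over an algebraically closed field of
characteristic zero, we show how to adjoin finitely many functions to its
coordinates so that all initial degenerations become irreducible and
generically reduced. The map from the Berkovich space onto the new
tropicalisation then has a canonical continuous section, and the
tropicalisation is the cone complex of a normal crossings compactification.
We also obtain continuous sections for varieties over function fields with
Abhyankar valuations, such as one-parameter degenerations.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:Intro}

Let $K$ be a field with a possibly trivial valuation
$v:K\to\RR\cup\{\infty\}$, and let $X$ be a closed subvariety of the torus
$\Gm^n$ over $K$, with coordinates $x_1,\ldots,x_n$. Varieties are reduced
and irreducible. The points of the Berkovich space $X^\an$ are the
valuations on $K[X]$ that agree with $v$ on $K$, topologised by pointwise
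convergence. Recording the values of the coordinates gives a continuous map
\[ \trop: X^\an \to \Trop(X) \subseteq \RR^n \]
onto the tropical variety. We call the tropicalisation \emph{faithful} if
this map has a continuous section.

A point $\xi\in\Trop(X)$ has \emph{multiplicity one} if the initial
degeneration $\ini_\xi X$, a subscheme of the torus over the residue field,
is geometrically irreducible and generically reduced. Gubler, Rabinoff and
Werner proved that the fibre of $\trop$ over such a point contains a
pointwise smallest valuation, its unique Shilov boundary point, and that
this valuation depends continuously on $\xi$; see
\cite[Theorem 10.6]{GRW16}, and \cite[Section 8]{GRW17} for general ground
fields. So if all points have multiplicity one, then there is a canonical
section.

Draisma and Postinghel \cite{DP} constructed sections for linear spaces, for
matrices of rank at most two, for Cayley's hyperdeterminant and, following
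\cite{CHW}, for Grassmannians of planes. These results rely on special
features of the varieties and of their coordinates, and multiplicity one
already fails for the Pl\"ucker coordinates on $\mathrm{Gr}(3,8)$ \cite{CL}.
Since analytification is the limit of all tropicalisations \cite{Payne}, one
asks whether better coordinates always exist. For non-zero
$f_1,\ldots,f_r\in K[X]$, let $X_f$ be the open set where no $f_j$ vanishes,
embedded in $\Gm^{n+r}$ by the $x_i$ and the $f_j$. We call $X_f$ a
\emph{refinement} of $X$.

In this paper we answer this question for constant coefficients in
characteristic zero. We prove that \emph{every subvariety of a torus over an
algebraically closed field of characteristic zero has a refinement whose
tropicalisation has multiplicity one at every point}
(Theorem~\ref{thm:Main}). The tropicalisation of this refinement is faithful
over every valued extension field (Theorem~\ref{thm:Constant}). We deduce
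that faithful refinements also exist for all varieties over function fields
with Abhyankar valuations (Theorem~\ref{thm:Abhyankar}). We do not obtain
multiplicity one for non-constant coefficients; see Problem~\ref{prb:Valued}.

The closest earlier results are of three kinds. First, Luxton and Qu
\cite{LQ} proved Tevelev's conjecture \cite{Tevelev} that, in characteristic
zero, every variety has a very affine open subset with smooth initial
degenerations. They add general hypersurfaces, and these produce large
multiplicities on maximal cones. Second, a skeleton \emph{fixed in advance}
can be embedded in a tropicalisation, by \cite{BPR} for curves and by
\cite{GRW16} in general, and one can give the maximal faces of its image
weight one \cite[Section 12]{APW}. But the functions used for this create
new faces, over which these results say nothing. Third, Jell \cite{Jell}
controlled the entire tropicalisation for Mumford curves; see also
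\cite{GJ}. To our knowledge no such theorem was known for surfaces.

The obstacle is that a new hypersurface meets a one-dimensional boundary
stratum in many points, all of which lie over the same cone. Telling them
apart takes further hypersurfaces, which cause the same problem again. We
escape from this loop with two constructions. The first is a nodal
hypersurface that provides all one-dimensional strata, including the ones
that it creates, with many units. The second uses these units to build
hypersurfaces that avoid the one-dimensional strata altogether.

Throughout, $k$ is an algebraically closed field of characteristic zero.
Section~\ref{sec:Models} translates multiplicity one into a property of
toroidal compactifications. Sections~\ref{sec:Nodal}
and~\ref{sec:Modifications} contain the two constructions, and
Section~\ref{sec:Main} combines them. In Section~\ref{sec:Sections} we turn
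to valued fields and sections.

\section{Models} \label{sec:Models}

Let $U$ be a smooth very affine variety over $k$ of dimension $d\geq 1$. We
lift the lattice $M:=k[U]^*/k^*$ to a subgroup of $k[U]^*$ and embed $U$ in
the torus $T$ with character lattice $M$. Then $\Trop(U)$ lies in
$N_\RR:=\operatorname{Hom}(M,\RR)$.

Let $U\subseteq\bU$ be a projective toroidal embedding without
self-intersection. We recall some facts from \cite[Chapter II]{KKMS}. The
strata $W_\sigma$ of $\bU$ are indexed by the cones $\sigma$ of a cone
complex $S$. They are smooth and irreducible of dimension $d-\dim\sigma$,
with normal closures. Each cone carries a lattice $M_\sigma$ of linear
functions. Near a point of $W_\sigma$ there are monomials $z^u$,
$u\in M_\sigma$, unique up to invertible functions, which define a smooth map
to $\operatorname{Spec}k[\sigma^\vee\cap M_\sigma]$.

We call a function on $S$ \emph{linear} if it restricts to an element of
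$M_\sigma$ on each $\sigma$, and \emph{concave} if it restricts to a minimum
of finitely many such elements. A linear function $h$ defines a line bundle
$\cO(h)$, locally generated by $z^h$, whose sections are regular functions on
$U$. Every unit on $U$ is locally a monomial, so it defines a linear
function, which we denote by the same letter. Together these functions give a
map $\theta:S\to N_\RR$, whose image is $\Trop(U)$ \cite{HKT,LQ}. We use two
operations.

\emph{Subdivision.} The domains of linearity of a concave function $\phi$
form a subdivision $S_\phi$. It is the complex of a normalised blow-up
$\bU_\phi\to\bU$, on which $\cO(\phi)$ is relatively ample. A star
subdivision is of this form, with $\phi$ positive on the new ray and zero on
all other rays.

\emph{Adding a divisor.} A section $f$ of $\cO(h)$ is \emph{transversal} if
its zero scheme $Z$ meets each stratum in a smooth, possibly empty, divisor.
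Then $U_f\subseteq\bU$ is again toroidal without self-intersection. Its
complex $S^f$ arises from $S$ by attaching a cone $\sigma\times\RR_{\geq0}$
for each component of $Z\cap W_\sigma$. If $\rho:S^f\to S$ is the projection
and $t$ is the new coordinate, extended by zero to $S$, then the unit $f$
defines the function $h\circ\rho+t$.

We call $\bU$ a \emph{model} if $\theta$ is injective on each cone and some
$\cO(h)$ is ample. A cone is \emph{unimodular} if $M\to M_\sigma$ is
surjective, and a model is unimodular if all of its cones are. Both
operations preserve these properties. On a stratum of a model, a power of the
ample bundle is trivialised by a unit. So no stratum of positive dimension is
complete, and every cone is a face of a cone of dimension $d$.

\begin{lm} \label{lm:Criterion}
If $U$ has a unimodular model for which $\theta$ is injective, then every
point of $\Trop(U)$ has multiplicity one.
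\end{lm}

\begin{proof}
The cones $\theta(\sigma)$ form a fan $\Sigma$, and $U\to T$ extends to a
morphism $\iota$ from $\bU$ to the toric variety $Y_\Sigma$. By unimodularity
the monomials $z^u$ can be taken from $M$. Hence the map
$T\times\bU\to Y_\Sigma$, $(g,y)\mapsto g^{-1}\iota(y)$, is smooth.

As the Gr\"obner fan is rational, it suffices to treat an integral point
$\xi$, say in the relative interior of $\theta(\sigma)$. The scheme
\[ \mathcal V:=\{(g,y,t)\in T\times\bU\times\mathbb A^1\mid
g^{-1}\iota(y)=t^\xi\} \]
is smooth over $\mathbb A^1$, and its fibre $\mathcal V_0$ is a torsor over
$W_\sigma$ under a torus. The projection $\mathcal V\to T\times\mathbb A^1$
is proper. Its image is the closure of the family $t^{-\xi}U$, $t\neq0$,
whose fibre at $0$ is $\ini_\xi U$. So $\ini_\xi U$ is irreducible. If
$\sigma$ is maximal, then $\mathcal V_0$ embeds in $T$ as a coset of a
subtorus. The projection is then a closed embedding, and $\ini_\xi U$ is
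reduced.

For general $\xi$, choose $\xi'$ such that $\xi+\epsilon\xi'$ is interior to
a maximal cone for all small $\epsilon>0$. The reduced scheme
$\ini_{\xi+\epsilon\xi'}U=\ini_{\xi'}\ini_\xi U$ is a flat degeneration of
$\ini_\xi U$ \cite[Chapter 2]{MS}, so the latter is generically reduced.
\end{proof}

We call the zero-dimensional strata of a model \emph{corners}, and the
one-dimensional strata \emph{curves}. Write $\sigma_p$ for the cone of a
corner $p$ and $\tau_C$ for that of a curve $C$. The points of
$\bC\setminus C$ are corners, the \emph{punctures} of $C$. For such a
puncture $p$, let $x_{p,C}\in M_{\sigma_p}$ be the primitive generator of the
ray of $\sigma_p^\vee$ that vanishes on $\tau_C$. Its monomial restricts to a
local parameter on $\bC$. Let $\Lambda$ be the reduced union of all $\bC$.
At a corner it is formally a union of coordinate axes, so sections of a line
bundle on the various $\bC$ glue to $\Lambda$ as soon as they agree at the
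corners.

We call a curve $C$ \emph{separated} if the homomorphisms
$\ord_p:k[C]^*\to\ZZ$ at its punctures are pairwise distinct. Rational curves
are separated. If all curves of a model are separated, then this remains true
after subdivision, since each new curve is isomorphic to an old one or to
$\Gm$.

Finally, call a linear function $h$ \emph{positive} if $\cO(h)$ is ample and
for every cone $\tau$ there is an $m\in M_\QQ$ such that $m-h$ is zero on
$\tau$ and positive on $\sigma\setminus\tau$ for all $\sigma\supseteq\tau$.
In that case a power of $\cO(h)$ has a section on $\overline{W_\tau}$ that is
non-zero exactly on $W_\tau$, namely a power of $m$.

\begin{lm} \label{lm:Positive}
Let $\bU$ be a model.
\begin{enumerate}
\item If $h$ is positive and $\phi$ is concave, then $jh+\phi$ is positive on
$S_\phi$ for all large $j$.
\item If $h$ is positive and $f$ is a transversal section of some $\cO(h')$,
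then $h\circ\rho$ is positive on $S^f$.
\item There is a subdivision that carries a positive function and whose cones
are mapped by $\theta$ onto cones of a single fan.
\end{enumerate}
\end{lm}

\begin{proof}
(1) Let $\tau'$ be a cone of $S_\phi$, let $\tau$ be the smallest cone of $S$
containing it, and let $m$ be as in the definition for $\tau$. Choose
$m'\in M_\QQ$ that restricts on $\tau$ to the average of the linear pieces of
$\phi$ that are minimal on $\tau'$. Then $m'-\phi$ is zero on $\tau'$ and
positive on $\tau\setminus\tau'$, so $jm+m'$ works for large $j$.

(2) For $\tau\times\RR_{\geq0}$ the element $m$ still works. For $\tau$ take
$m+\epsilon(f-m')$, where $m'\in M_\QQ$ agrees with $f$ on $\tau$ and
$\epsilon>0$ is small.

(3) Choose $m_i\in M$ spanning $M_\QQ$ such that each $\theta(\sigma)$ is a
union of cones of the arrangement of hyperplanes $m_i^\perp$, and subdivide
by $h_0:=-\sum_i|m_i|$. Then $\cO(h_0)$ is globally generated, and $h_0$
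satisfies the condition on cones. If $\cO(h_1)$ is ample on the subdivided
model, then $jh_0+h_1$ is positive for large $j$.
\end{proof}

The next lemma uses the argument of Luxton and Qu \cite{LQ}.

\begin{lm} \label{lm:Start}
Every subvariety of a torus, of dimension $d\geq1$, has a principal open
subset with a smooth unimodular model that carries a positive function.
\end{lm}

\begin{proof}
Take a smooth principal open subset. By Hironaka's theorem it has a
projective compactification with simple normal crossings boundary
$\sum_iD_i$ that supports an ample divisor $H$. We may assume that $H$ and
all $H-D_i$ are very ample. Add $d+1$ general members of each of these linear
systems to the boundary. For any stratum, each system has an added member
that does not contain it. Ratios of the defining sections therefore give
units that are local equations for the boundary components along that
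stratum. So we have a unimodular model. Apply Lemma~\ref{lm:Positive}(3),
resolve by star subdivisions, and use Lemma~\ref{lm:Positive}(1).
\end{proof}

\section{A nodal hypersurface} \label{sec:Nodal}

In this section we make all curves separated. In exchange we lose
unimodularity at some corners, in a way that the next section will repair.

\begin{prop} \label{prop:Nodal}
Let $d\geq2$, and suppose that $U$ has a smooth unimodular model with a
positive function. Then some principal open subset $U'\subseteq U$ has a
model, a linear function $h'$ with $\cO(h')$ ample, and a section $\bar f$ of
$\cO(h')$ on the union of the closures of the curves, such that:
\begin{enumerate}
\item all curves are separated;
\item the zeros of $\bar f$ are corners, and their cones are unimodular;
\item at every other corner $p$, the lattice $M_{\sigma_p}$ is generated by
the units of $U'$ together with any odd multiple of $h'$.
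\end{enumerate}
\end{prop}

The new punctures come from the following lemma. Jacobians are also the
source of the functions on Mumford curves in \cite{Jell}.

\begin{lm} \label{lm:Jacobian}
Let $\bC$ be a smooth projective curve of genus $g$, let $P\subseteq\bC$ be
finite and non-empty, and set $C:=\bC\setminus P$ and $\gamma:=g+|P|-1$. Let
$D$ be a divisor on $C$ of positive degree $\delta\geq9\gamma$, and let
$q\geq1$. Then there are pairwise distinct points $p_{i,c}\in C$, for
$i\in\ZZ/q$ and $1\leq c\leq\delta$, such that:
\begin{enumerate}
\item for each $i$, both $\sum_cp_{i,c}-D$ and $\sum_cp_{i-c,c}-D$ are
divisors of rational functions that are equal to $1$ on $P$;
\item some unit on $C\setminus\{p_{i,c}\}_{i,c}$ has pairwise distinct orders
at the points of $P$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $J$ be the Jacobian and $J_P$ the generalised Jacobian with modulus $P$.
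Their invariant one-forms pull back isomorphically to $H^0(\Omega_{\bC})$ and
to the $\gamma$-dimensional space $H^0(\Omega_{\bC}(P))$, respectively
\cite[Chapter V]{Serre}. Among the indices $c$ choose three disjoint blocks,
each consisting of $\gamma$ pairs of consecutive indices and $\gamma$ further
indices, which we call marked. Choose distinct integers $\beta_p$, $p\in P$,
with sum $3\gamma$. Consider the map
\[ \alpha:C^{q\delta}\to G:=J_P^q\times J_P^{q-1}\times J \]
whose components are the classes of
\[ \sum_cp_{i,c}-D\ \ (\text{all } i),\qquad
\sum_cp_{i-c,c}-D\ \ (i\neq0),\qquad
\sum_{c\text{ marked}}p_{0,c}-\sum_{p\in P}\beta_p\,p. \]
We need a zero of $\alpha$ with distinct coordinates; the omitted relation
for $i=0$ then follows by summing the others.

The map $\alpha$ is a sum of maps that each depend on one point. We claim
that the contribution of each block is dominant. Choose
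$z_1,\ldots,z_\gamma\in C$ such that no non-zero element of
$H^0(\Omega_{\bC}(P))$ vanishes at all of them. Set $p_{i,c}:=z_j$ for all
$i$ when $c$ belongs to the $j$-th pair or is the $j$-th marked index of the
block. Suppose that an invariant form $((\omega_i),(\eta_i),\zeta)$ on $G$,
where $\eta_0:=0$, pulls back to zero at this point. The $j$-th pair $c,c+1$
gives
\[ \omega_i(z_j)+\eta_{i+c}(z_j)=0=\omega_i(z_j)+\eta_{i+c+1}(z_j)
\quad\text{for all } i. \]
Hence all $\eta_i$ and $\omega_i$ vanish at all $z_j$, so they are zero. The
marked indices now give $\zeta=0$. This proves the claim.

Let $V\subseteq C^{q\delta}$ be the non-empty open set where the
contributions of all three blocks are smooth. Then $\alpha|_V$ is smooth. It
is surjective, because $G$ is the sum of any two dense open subsets. A
diagonal $p_{i,c}=p_{i',c'}$ leaves at least one block unconstrained, so
$\alpha$ is also smooth on its intersection with $V$. Hence each diagonal
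meets the non-empty fibre $\alpha^{-1}(0)\cap V$ in a subset of smaller
dimension.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Nodal}]
Let $h$ be positive, set $L:=\cO(h)$, and let $\Lambda_2$ be the union of the
closures of the two-dimensional strata. After replacing $h$ by a multiple, we
may assume that $L$ is very ample, that its sections on $\Lambda$ and on
$\Lambda_2$ extend to $\bU$, that $I_\Lambda\otimes L$ and
$I_{\Lambda_2}\otimes L$ are globally generated, and that the degree
$\delta_C$ of $L$ on each $\bC$ is as large as Lemma~\ref{lm:Jacobian}
requires. By positivity we may also assume that $L$ has a section $s$ whose
zero set on $\Lambda_2$ is exactly $\Lambda$.

\emph{The new punctures.} Fix a section of $L$ that vanishes at no corner,
and an integer $q\geq\max(3,\sum_C\delta_C)$. Apply Lemma~\ref{lm:Jacobian}
to each curve $C$, with $D$ the divisor of this section. Let $Q$ be the set
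of all points obtained. Multiplying the section by the functions from the
lemma and gluing, we get sections $a_i,b_i$ ($i\in\ZZ/q$) of $L$ on
$\Lambda$, all of whose zeros are simple and lie in $Q$. Each point of $Q$ is
a zero of exactly one $a_i$ and exactly one $b_{i'}$. We shift the labels of
the $b_{i'}$ on each curve so that the differences $i'-i$ on different curves
fill disjoint intervals in $\ZZ/q$. Then the pair $(i,i')$ determines the
point.

The curves $C\setminus Q$ are separated. Indeed, two old punctures are
distinguished by Lemma~\ref{lm:Jacobian}(2), and a point of $Q$ is
distinguished from any other puncture by a ratio of two $a_i$ or of two
$b_i$.

\emph{The hypersurface.} Extend the $a_i$ and $b_i$ to $\bU$ in a general
manner, and set
\[ F:=\prod_ia_ib_i+\lambda s^{2q}+G \]
with $\lambda\in k^*$ and $G\in H^0(I_{\Lambda_2}\otimes L^{2q})$ general.
The linear system spanned by these terms has base locus $Q$. By Bertini's
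theorem, the zero scheme $Z$ of $F$ is transversal to all strata away from
$Q$.

Let $p\in Q$ lie on $C$. By unimodularity there are units
$y_1,\ldots,y_{d-1}$ that are local equations for the boundary components
through $p$. Complete them to local coordinates with a function $t$. The
ideals of $\Lambda$ and $\Lambda_2$ at $p$ are generated by the $y_j$ and by
the $y_jy_{j'}$ with $j\neq j'$, respectively. So $F$ vanishes to order two
at $p$, and its quadratic part is proportional to
\[ F_2=\Big(t+\sum_j\alpha_jy_j\Big)\Big(t+\sum_j\alpha'_jy_j\Big)
+\sum_{j<j'}c_{jj'}y_jy_{j'} \]
with general coefficients. This is a general quadratic form, so it is
non-degenerate on every subspace obtained by setting some of the $y_j$ to
zero. Let $\bU'$ be the blow-up of $\bU$ in $Q$, with exceptional divisors
$E_p$. It follows that $\bU'$ is a simple normal crossings compactification
of $U':=U_F$.

\emph{The new curves.} Besides the $C\setminus Q$, the curves of $\bU'$ are
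lines and conics in the $E_p$, which are rational, and the components of
$Z\cap Y$ for the two-dimensional strata $Y$ of $\bU$. On $Z\cap Y$ we have
$\prod_ia_ib_i=-\lambda s^{2q}\neq0$, so all ratios of the $a_i$ and $b_i$
are units. The punctures of $Z\cap Y$ are the two branches at each node
$p\in Q\cap\bY$. If $p$ has the label $(i,i')$, then on one branch $a_i$ has
order at least two and $b_{i'}$ has order one. On the other branch these
roles are reversed, and on both the remaining $2q-2$ sections have order
zero. Hence different punctures have different vectors of $2q$ orders. Any
two of these vectors have a common zero entry, so the ratios distinguish
them. This proves (1).

\emph{The new cones.} The cones of strata outside the $E_p$ are unimodular,
since they come from adding a transversal divisor. The closure of any stratum
inside $E_p$ contains a corner, and these corners are of two types. The first
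type is a point of $E_p\cap Z\cap\bY$, where we may assume that $\bY$ is
given by $y_2=\cdots=y_{d-1}=0$. Let $m$ be a unit of $U$ that generates
$L^{2q}$ near $p$. Then $y_1$, the $y_j/y_1$, and $F/(my_1^2)$ are local
equations for the boundary components, so the cone is unimodular. The second
type is the point $o_p:=E_p\cap\bC$. Its lattice is generated by the $y_j$
and $t$, and $F/m$ is $t^2$ times an invertible function there. In particular
$\theta$ is injective on all cones.

Let $e$ be the linear function with $\cO(e)=\cO(-\sum_pE_p)$, and define $h$
on the new complex by the pull-back of $L$. Take $j>q$ so large that
$\cO(jh+e)$ is ample, and set $h':=3(jh+e)$. At $o_p$ the function $e$
corresponds to $t$, and $h$ is a combination of the $y_j$. So (3) holds at
$o_p$.

\emph{The section.} It remains to find $\bar f$ vanishing exactly at the
corners other than the $o_p$. Since $\prod_ia_i$ cuts out $Q\cap C$ on $\bC$,
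the bundle $\cO(jh+e)$ restricts to $L^{j-q}$ there. This has a section that
vanishes exactly at the old punctures, and we take its cube. On the closure
of $Z\cap Y$ we take $s^{3j}$. A line in $E_p$ has three punctures, one of
which is $o_p$, and $\cO(h')$ has degree $3$ on it. We take a section that
vanishes exactly at the other two, scaled to have the correct value at $o_p$.
A conic has four punctures and $\cO(h')$ has degree $6$ on it, so there is a
section that vanishes exactly at these. All these sections glue.
\end{proof}

\section{Modifications} \label{sec:Modifications}

In this section $\bU$ is a model of dimension $d\geq2$, the bundle $\cO(h)$
is ample, and $\bar f$ is a section of $\cO(h)|_\Lambda$ whose zero set $P$
consists of corners. Write $a_{p,C}$ for the order of $\bar f|_{\bC}$ at a
puncture $p$. We extend a power of $\bar f$ to a function whose zero set
crosses $\Lambda$ only in $P$. Adding this function to the coordinates is a
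tropical modification, an operation used in \cite{CM} to repair
tropicalisations of plane curves.

We say that two distinct maximal cones \emph{overlap} if their images under
$\theta$ meet in a set of dimension $d$. We then use $\theta$ to identify
their linear spans. The following condition will be used once.
\begin{itemize}
\item[$(*)$] The set $P$ contains all corners. If $\sigma_p$ and
$\sigma_{p'}$ overlap, then
\[ h|_{\sigma_p}+a_{p,C}\,x_{p,C}\neq h|_{\sigma_{p'}}+a_{p',C'}\,x_{p',C'} \]
for all curves $C$ and $C'$ with punctures $p$ and $p'$, respectively.
\end{itemize}

\begin{prop} \label{prop:Modification}
There are an odd integer $\ell>0$, a concave function $\phi$ that vanishes
outside the interiors of the cones $\sigma_p$ with $p\in P$, and a
transversal section $f$ of $\cO(\ell h+\phi)$ on $\bU_\phi$, with the
following properties. Call a $(d-1)$-dimensional cone of $S_\phi$ a
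\emph{wall} if it is not a cone of $S$.
\begin{enumerate}
\item The complex $S':=(S_\phi)^f$ has exactly one cone
$\tau\times\RR_{\geq0}$ if $\tau$ is a wall or $\dim\tau\leq d-2$, and none
for the other cones $\tau$ of $S_\phi$.
\item If all curves of $\bU$ are separated, then so are all curves of the new
model.
\item If $(*)$ holds, then no two maximal cones of $S'$ overlap.
\end{enumerate}
\end{prop}

The local picture for surfaces is simple.

\begin{ex}
Let $p\in P$ be a smooth corner of a surface, with local coordinates
$y_1,y_2$, where $\bar f$ has orders $a$ and $a'$ along the axes. We can take
$f$ to have the Newton polygon of
$y_1^{\ell a}+(y_1y_2)^m+y_2^{\ell a'}$, where $m$ is a prime that depends on
$p$ and $\ell$ is a much larger prime. Both edges have lattice length one, so
each of the two walls accounts for a single branch of the curve $f=0$. The
slopes of these branches tell the corners apart. \hfill$\diamondsuit$
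\end{ex}

\begin{proof}[Proof of Proposition~\ref{prop:Modification}]
We may replace $\cO(h)$ and $\bar f$ by an odd power. So assume that all
sections of $\cO(h)|_\Lambda$ extend to $\bU$, and that
$a_{p,C}\geq2g(\bC)+|\bC\setminus C|$ for $p\in P$. Let $f_0$ extend
$\bar f$.

For each $p\in P$ there is a section $g_p$ of $\cO(h)$ with $g_p(p)\neq0$
whose restriction to each $\bC$ vanishes to order at least
$\max(a_{p',C},1)$ at each puncture $p'\neq p$. Indeed, take zero on the
$\bC$ that do not contain $p$. On the others, the vanishing conditions leave
a line bundle of degree at least $2g(\bC)$, which has no base points.

\emph{The Newton polyhedra.} Let $p\in P$. Perform star subdivisions of
$\sigma_p^\vee$ in the interior of every face of dimension at least two, in
order of decreasing dimension. Then perform further star subdivisions to
obtain a smooth fan $\mathcal T_p$. Call the primitive generator of a ray of
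$\mathcal T_p$ \emph{outer} if it is one of the $x_{p,C}$, and \emph{inner}
otherwise. No cone contains two outer generators, and every face of
$\sigma_p^\vee$ of dimension at least two has an inner generator in its
relative interior.

Add up the concave functions of the successive star subdivisions with rapidly
decreasing positive weights. This gives a function $\psi$ that is strictly
concave with respect to $\mathcal T_p$, zero on the outer generators, and
positive on the inner ones. Strict concavity persists under small changes of
the values on the generators. Fix a large real number $\lambda$. For each
inner generator $u$ choose a prime $m_u$ with $\lambda/m_u$ close to
$\psi(u)$, such that these primes are distinct and exceed all $a_{p,C}$. For
$u=x_{p,C}$ set $m_u:=\ell a_{p,C}$, where $\ell$ is a much larger prime.

The piecewise linear function with values $\lambda/m_u$ on the generators is
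then strictly concave. The locus where it is at least $\lambda$ is a
polyhedron whose bounded faces are the simplices with vertices $m_uu$, one
simplex for each non-zero cone of $\mathcal T_p$. Each bounded edge has
lattice length one: if it joins $m_uu$ and $m_{u'}u'$, then $u,u'$ are part
of a lattice basis and $m_u,m_{u'}$ are coprime. Define
\[ \phi|_{\sigma_p}:=\min_um_uu, \]
and set $\phi:=0$ elsewhere. This function vanishes on the boundary of
$\sigma_p$, and the walls in $\sigma_p$ correspond to the bounded edges.

We impose two further conditions for distinct $p,p'\in P$.
\begin{itemize}
\item[(i)] A wall in $\sigma_p$ and a wall in $\sigma_{p'}$ span different
subspaces of $N_\RR$.
\item[(ii)] If $\sigma_p$ and $\sigma_{p'}$ overlap, $u$ is an inner
generator of $\mathcal T_p$, and $u'$ is any generator of $\mathcal T_{p'}$,
then $\ell h|_{\sigma_p}+m_uu\neq\ell h|_{\sigma_{p'}}+m_{u'}u'$.
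\end{itemize}
Every bounded edge has an inner vertex. Varying the corresponding $m_u$ moves
the wall, or the function, on $\sigma_p$ and not that on $\sigma_{p'}$. So
(i) and (ii) hold outside a proper Zariski closed set of values of $\ell$ and
the inner $m_u$. By the prime number theorem, the number of candidates for
each $m_u$ tends to infinity with $\lambda$. Hence we can fix the inner $m_u$
so that (i) and (ii) hold for all large primes $\ell$.

\emph{Global generation.} We claim that $\cO(\ell h+\phi)$ is globally
generated on $\bU_\phi$ for large $\ell$. Write $I:=I_\Lambda$. In the local
ring at $p\in P$, let $A_p$ be the ideal generated by the
$z^{a_{p,C}x_{p,C}}$, and let $B_p$ be the ideal generated by the $z^{m_uu}$
with $u$ inner. The radical of $B_p$ is $I$. Choose $c$ with
$I^c\subseteq B_p$ for all $p\in P$. Choose coherent ideal sheaves
$\mathcal B_p\subseteq I$ with stalk $B_p$ at $p$, and $b\geq1$ such that all
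$\mathcal B_p\otimes\cO(bh)$ are globally generated. None of this depends on
$\ell$, and we take $\ell>2bc$.

Let $\nu$ be a real valuation of $k(U)$ centred at $p\in P$. It defines a
point of $\sigma_p$, where $\phi$ takes the value
\[ \phi(\nu)=\min\{\ell\nu(A_p),\nu(B_p)\}
\leq\min\{\ell\nu(A_p),c\nu(I)\}. \]
A section of $\cO(\ell h)$ is a section of $\cO(\ell h+\phi)$ if its value is
at least $\phi(\nu)$ for all such $\nu$. It is then non-zero at the centre of
$\nu$ on $\bU_\phi$ exactly when equality holds. We exhibit three kinds of
sections.

First, modulo $I$ we have $f_0\equiv\sum_C\epsilon_Cz^{a_{p,C}x_{p,C}}$ with
invertible $\epsilon_C$. Hence $\nu(f_0^\ell)\geq\phi(\nu)$. Suppose that
$\phi(\nu)=\ell\nu(A_p)$. Then $2\nu(A_p)<\nu(I)$. The product of two
different generators of $A_p$ lies in $I$, so exactly one generator has value
$\nu(A_p)$. Therefore $\nu(f_0^\ell)=\phi(\nu)$ in this case.

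Second, consider $g_p^{\ell-b}G$ with $G$ a section of
$\mathcal B_p\otimes\cO(bh)$. These sections generate $B_p$ at $p$. So if
$\nu$ is centred at $p$, then they all have value at least $\phi(\nu)$, and
one of them attains it when $\phi(\nu)=\nu(B_p)$. At any other $p'\in P$ we
have $g_p\in A_{p'}+I$ and $G\in I$. For $\nu$ centred at $p'$ this gives
\[ \nu(g_p^{\ell-b}G)\geq(\ell-b)\min\{\nu(A_{p'}),\nu(I)\}+\nu(I)
\geq\ell\min\{\nu(A_{p'}),\nu(I)/b\}\geq\phi(\nu). \]

Third, all sections of $I^c\otimes\cO(\ell h)$ are sections of
$\cO(\ell h+\phi)$. For large $\ell$ they embed $\bU\setminus\Lambda$ in a
projective space.

The first two kinds have no common zero above $P$, and $f_0^\ell$ has no zero
on $\Lambda\setminus P$. This proves the claim.

\emph{The new strata.} Let $f$ be a general section. It is transversal by
Bertini's theorem. If $C$ is a curve of $\bU$, then
$\phi=\ell a_{p,C}x_{p,C}$ on the maximal cone of $S_\phi$ adjacent to
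$\tau_C$ in $\sigma_p$. So $f_0^\ell$ trivialises $\cO(\ell h+\phi)$ on
$\bC$, and $f$ has no zero on $C$. The closure of a stratum above $p\in P$ is
the toric variety of a bounded face of the polyhedron, and our bundle
restricts to the ample bundle of that face. For a wall it has degree one, so
$f$ has exactly one zero on the corresponding curve. On every stratum of
dimension at least two, the linear system defines a map with finite fibres.
So the zero set of $f$ on that stratum is non-empty and irreducible
\cite[Th\'eor\`eme 6.3]{Jouanolou}. This proves (1).

The curves of the new model are the old curves, the rational curves of the
walls, and the zero sets of $f$ on the strata $W_\tau$ with $\dim\tau=d-2$.
The punctures of a curve of the last kind correspond to the walls
$\omega\supseteq\tau$. Any $m\in M$ that vanishes on $\tau$ restricts to a
unit on this curve. Its order at the puncture of $\omega$ is its value at a
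fixed point of $\omega\setminus\tau$. Two different walls containing $\tau$
give different rays in $N_\RR/\langle\theta(\tau)\rangle$. If they lie in the
same $\sigma_p$, this holds because $\theta$ is injective on $\sigma_p$, and
otherwise it holds by (i). This proves (2).

For (3) it suffices to compare images under $(\theta\circ\rho,f)$. The image
of a maximal cone of $S'$ is either the vertical cone above the graph of
$\ell h+\phi$ on a wall, or a piece of the graph of some $\ell h+m_uu$. Cones
of different kinds do not overlap, and neither do two cones above the same
$\sigma_p$. Vertical cones above different $\sigma_p$ do not overlap by (i).
Pieces of the graph above different $\sigma_p$ do not overlap by (ii) and
$(*)$.
\end{proof}

\section{Multiplicity one} \label{sec:Main}

We can now prove the main result.

\begin{thm} \label{thm:Main}
Let $X\subseteq\Gm^n$ be a closed subvariety over an algebraically closed
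field $k$ of characteristic zero. Then there are non-zero
$f_1,\ldots,f_r\in k[X]$ such that every point of $\Trop(X_f)$ has
multiplicity one. Moreover, $X_f$ has a smooth projective compactification
with simple normal crossings boundary, whose cone complex is mapped
bijectively and unimodularly onto $\Trop(X_f)$.
\end{thm}

\begin{proof}
We may assume that $d:=\dim X\geq1$. It suffices to find a principal open
subset $U\subseteq X$ with a unimodular model for which $\theta$ is
injective. Indeed, star subdivisions make this model smooth, and
Lemma~\ref{lm:Criterion} applies. We can choose $f_j\in k[X]$ that define $U$
and generate $M$. Then $X_f=U$, and $T$ embeds in $\Gm^{n+r}$ as a translate
of a subtorus.

Start with the model from Lemma~\ref{lm:Start}. If $d=1$, remove the set $Q$
constructed in the proof of Proposition~\ref{prop:Nodal}; it is the zero set
of $\prod_ia_i$. The homomorphisms $\ord_p$ at the punctures are then
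pairwise distinct. They are surjective, by unimodularity at the old punctures
and by the ratios of the $a_i$ at the new ones. So they span distinct rays,
and we are done. From now on let $d\geq2$. We proceed in three steps, reusing
the notation $U,\bU,S$ after each.

\emph{Step 1: a unimodular model with separated curves.} Apply
Proposition~\ref{prop:Nodal}, and then apply
Proposition~\ref{prop:Modification} to its output $h',\bar f$. All curves
remain separated. The cones above the $\sigma_p$ with $\bar f(p)=0$ are
unimodular, because those $\sigma_p$ are. The other maximal cones are not
subdivided, and on them the new unit $f$ equals $\ell h'$ with $\ell$ odd. So
they become unimodular by Proposition~\ref{prop:Nodal}(3).

\emph{Step 2: removing overlaps.} Subdivide so that there is a positive
function $h$. After passing to a multiple, $\cO(h)$ has a section $\bar f$ on
$\Lambda$ whose zeros are exactly the corners. Take a small element
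$(\epsilon_C)_C$ of $\prod_C(k[C]^*/k^*)\otimes\QQ$ and a common denominator
$j$. Replacing $h$ by $jh$ and $\bar f|_{\bC}$ by $\bar f^j\epsilon_C^j$
changes the orders into the positive integers $j(a_{p,C}+\ord_p\epsilon_C)$.

We claim that each equality forbidden by $(*)$ confines $(\epsilon_C)_C$ to a
proper affine subspace. If $C\neq C'$, this holds because $\ord_p$ is
non-zero on $k[C]^*$. If $C=C'$, then the overlapping cones $\sigma_p$ and
$\sigma_{p'}$ lie on the same side of $\tau_C$, and unimodularity gives
$x_{p,C}=x_{p',C}$. The equality therefore prescribes the value of
$\ord_p\epsilon_C-\ord_{p'}\epsilon_C$, which is a non-zero functional since
$C$ is separated. So we can arrange $(*)$. Now
Proposition~\ref{prop:Modification} yields a unimodular model in which no two
maximal cones overlap.

\emph{Step 3: removing the remaining double points.} Subdivide as in
Lemma~\ref{lm:Positive}(3). Two distinct points of $S$ with the same image
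now lie in the relative interiors of distinct cones $\tau,\tau'$ with
$\theta(\tau)=\theta(\tau')$. By Step 2 these cones have dimension less than
$d$. Pass to a barycentric subdivision $S_0$. For each non-zero cone $\tau$
of $S$, let $g_\tau$ be a linear function on $S_0$ that is positive on the
barycentric ray of $\tau$ and zero on all other rays. It is positive on the
relative interior of $\tau$ and zero on every other cone of $S$ of the same
dimension.

By Lemma~\ref{lm:Positive}(1) there is a positive function $h_0$ on $S_0$
such that all $h_0+g_\tau$ are positive. Let $\mathcal H$ be the finite set
consisting of $h_0$ and the $h_0+g_\tau$, and let $B_0$ be the union of the
cones of $S_0$ of dimension less than $d$. Then \emph{any two distinct points
of $S_0$ with the same image under $\theta$ lie in $B_0$, and some function
in $\mathcal H$ takes different values on them}.

We now construct complexes $S_j=(S_{j-1})'$ by repeated use of
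Proposition~\ref{prop:Modification}, with data $\phi_j$ and $f_j$. Let
$\rho_j:S_j\to S_0$ be the projection and set $B_j:=\rho_j^{-1}(B_0)$. We
maintain two properties:
\begin{itemize}
\item[(a)] $B_j$ is a union of cones of dimension less than $d$;
\item[(b)] for each $h\in\mathcal H$, some positive function on $S_j$ agrees
on $B_j$ with a positive multiple of $h\circ\rho_j$.
\end{itemize}
Suppose that these hold for $j-1$. Then $\phi_j$ vanishes on $B_{j-1}$, and
$B_{j-1}$ contains no wall. So within $B_{j-1}$ only the cones of dimension
at most $d-2$ acquire a vertical cone, which gives (a). Property (b) follows
from Lemma~\ref{lm:Positive}(1) and (2).

At each stage we choose an $h\in\mathcal H$ and apply the proposition to a
multiple of the corresponding function in (b), with a section vanishing
exactly at the corners. Then
\begin{equation} \label{eq:fj}
f_j=n_j\,h\circ\rho_j+t_j\quad\text{on } B_j,
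\end{equation}
where $n_j>0$ and $t_j$ is the new vertical coordinate. We choose each
$h\in\mathcal H$ exactly $2d-1$ times, and we claim that $\theta$ is
injective on the final complex.

Let $w,w'$ be points of that complex on which all units take equal values,
and let $w_j,w'_j$ be their images in $S_j$. Suppose that $w_0\neq w'_0$.
Then $w_0,w'_0\in B_0$, and $h(w_0)\neq h(w'_0)$ for some $h\in\mathcal H$.
Whenever $t_j(w_j)>0$, the smallest cone containing $w_j$ has dimension one
more than the smallest cone containing $w_{j-1}$. By (a) this happens for at
most $d-1$ indices $j$, and the same is true for $w'$. So among the $2d-1$
indices at which $h$ was chosen, there is one with $t_j(w_j)=t_j(w'_j)=0$.
Then \eqref{eq:fj} gives $f_j(w_j)\neq f_j(w'_j)$, a contradiction.

Hence $w_0=w'_0$. By Proposition~\ref{prop:Modification}(1), a point of $S_j$
is determined by its image in $S_{j-1}$ and the value of $f_j$. By induction
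we obtain $w=w'$. The final model is unimodular, so the proof is complete.
\end{proof}

\begin{re}
The theorem applies to any refinement of $X$ in place of $X$, so the
refinements that it produces are cofinal among all refinements. For each of
them, the link of $\Trop(X_f)$ at the origin is homeomorphic to the dual
boundary complex of $X_f$. We do not claim that their initial degenerations
are smooth.
\end{re}

\section{Continuous sections} \label{sec:Sections}

We first consider constant coefficients, the setting of the Grassmannians,
matrix varieties and discriminants studied in \cite{DP}.

\begin{thm} \label{thm:Constant}
Every closed subvariety $X\subseteq\Gm^n$ over $k$ has a refinement $X_f$
with the following property. For every valued field $K\supseteq k$ whose
valuation is trivial on $k$, each fibre of
$\trop:(X_f)_K^\an\to\Trop(X_f)$ contains a smallest valuation, and these
valuations form a continuous section.
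\end{thm}

\begin{proof}
Take $X_f$ as in Theorem~\ref{thm:Main}. Completing $K$ does not change the
topological space $(X_f)_K^\an$. The initial degenerations over $K$ arise
from those over $k$ by extension of scalars, so all points have multiplicity
one. Now apply the theorem of Gubler, Rabinoff and Werner quoted in
Section~\ref{sec:Intro}.
\end{proof}

\begin{re}
If $X$ is stable under a subtorus $H\subseteq\Gm^n$, then $X\cong H\times X'$
by a monomial change of coordinates. Applying the theorem to $X'$, we may
take the $f_j$ to be $H$-invariant. In particular, the torus part of every
Grassmannian and of every $A$-discriminant in characteristic zero becomes
faithful after adding finitely many invariant functions.
\end{re}

\begin{re}
The section extends to a compactification. Let $\overline{X_f}$ be a tropical
compactification in a toric variety $Y$, that is, one for which the
multiplication map to $Y$ is flat and surjective \cite{Tevelev}. It meets
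each orbit in the expected dimension, and the product of this intersection
with a torus is an initial degeneration of $X_f$. So all points at infinity
have multiplicity one as well. By \cite[Theorem 8.15]{GRW17}, these two
properties imply that the section is continuous on the whole extended
tropicalisation.
\end{re}

Next we allow non-constant coefficients. Let $K$ be a finitely generated
extension of $k$. A valuation $v$ on $K$ is an \emph{Abhyankar valuation}
over $k$ if there is a transcendence basis $y_1,\ldots,y_e$ on which it is
monomial:
\[ v\Big(\sum_\alpha c_\alpha y^\alpha\Big)
=\min\{\alpha\cdot v(y)\mid c_\alpha\neq0\}\qquad(c_\alpha\in k). \]
The basic example is the function field of a curve with the order of
vanishing at a point. A variety over this field is a one-parameter
degeneration.

\begin{thm} \label{thm:Abhyankar}
Let $K$ be a finitely generated extension of $k$ with an Abhyankar valuation
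$v$. Then every closed subvariety $X\subseteq\Gm^n$ over $K$ has a refinement
$X_f$ such that each fibre of $\trop:X_f^\an\to\Trop(X_f)$ contains a
smallest valuation, and these valuations form a continuous section.
\end{thm}

\begin{proof}
The restriction of $v$ to $k(y_1,\ldots,y_e)$ has finitely many extensions to
$K$. Enlarge the transcendence basis to a finite tuple $y$ of non-zero
generators of $K$, such that $v$ is the only extension with the values
$v(y)$. Set $R:=k[y^{\pm1}]\subseteq K$, and let $\mathcal X$ be the very
affine variety over $k$ with coordinate ring $R[x^{\pm1}]\subseteq K[X]$.
Choose $f_1,\ldots,f_r$ for $\mathcal X$ as in Theorem~\ref{thm:Constant}.
Then $K[X_f]$ is the localisation of $k[\mathcal X_f]$ at $R\setminus\{0\}$.

Let $\xi\in\Trop(X_f)$, and let $w'\in X_f^\an$ lie above $\xi$. Its
restriction to $k[\mathcal X_f]$ lies above $(v(y),\xi)$. Let $w_\xi$ be the
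smallest valuation of $k[\mathcal X_f]$ above this point, for the trivial
valuation on $k$. Then $w_\xi\leq w'$, so $w_\xi\leq v$ on $R$. In particular
$w_\xi$ is finite on $R\setminus\{0\}$ and extends to $K[X_f]$. On
$k[y_1,\ldots,y_e]$ the monomial valuation $v$ is the smallest one with the
given values on the variables, so there $w_\xi=v$. By the choice of $y$ it
follows that $w_\xi=v$ on $K$.

Thus $w_\xi\in X_f^\an$. For $g\in k[\mathcal X_f]$ and non-zero $a\in R$ we
have $w_\xi(g/a)=w_\xi(g)-v(a)$. This shows that $w_\xi$ is the smallest
point of its fibre, and that it depends continuously on $\xi$.
\end{proof}

Theorem~\ref{thm:Abhyankar} concerns the field $K$ itself. Our hypersurfaces
create boundary curves that are ramified over the base of the degeneration,
so the smallest valuation in a fibre may split into several points over the
algebraic closure of $K$. This leaves the following question open.

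\begin{prb} \label{prb:Valued}
Does every subvariety of a torus over an algebraically closed, non-trivially
valued field have a refinement whose tropicalisation has multiplicity one at
every point?
\end{prb}

\end{document}
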